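\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\EL}{\mathrm{EL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\hh}{\operatorname{ht}}
\newcommand{\p}{\mathfrak p}
\newcommand{\q}{\mathfrak q}
\newcommand{\CS}{\mathcal S}

\begin{document}

\begin{center}
{\bf \large Splitting problem for projective modules over Noetherian rings}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\section{Introduction}

In this paper a ring is always commutative and Noetherian, and a module is always finitely generated.

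Let $P$ be a projective module of rank $n$ over a ring $A$ of dimension $d$. We say that $P$ {\it splits} if $P\cong Q\oplus A$ for some $Q$. By a theorem of Serre (\ref{serre}), this always happens when $n>d$. For $n\leq d$, the splitting problem asks for an obstruction that plays the role of the Euler class of a vector bundle. Nori proposed to construct it from the zeros of a general linear form $P\to A$. The main known results in top rank are the following.

\begin{theorem}\label{known}
Assume that $n=d\geq 2$.

$(i)$ If $A$ is smooth over an algebraically closed field, then $P$ splits exactly when its top Chern class vanishes (Murthy \cite{Mu}).

$(ii)$ If $A$ is smooth over an infinite perfect field and $\det P$ is trivial, then $P$ splits exactly when Nori's class vanishes (Bhatwadekar and Sridharan \cite{BS1}). Morel \cite{Mo} gave a cohomological obstruction for smooth algebras over perfect fields.

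$(iii)$ If $A$ contains $\mathbb Q$ and $\chi:L\cong\det P$, then there is a class $e(P,\chi)$ in the Euler class group $E(A,L)$ which vanishes exactly when $P$ splits (Bhatwadekar and Sridharan \cite{BS2}).

$(iv)$ If all residue fields of $A$ are infinite and $\det P$ is trivial, then $P$ splits exactly when a class in $H^d_{\rm Zar}(\Spec A,K_d^{MW})$ vanishes (Schlichting \cite{Sc}).
\end{theorem}

The group $E(A,L)$ makes sense for every ring. The hypothesis in $(iii)$ is used to show that the class does not depend on the linear form. Two forms are joined by a homotopy, and a theorem of Rao \cite{Ra} is applied which needs $(d-1)!$ to be a unit. This is no restriction for $d=2$, but it leaves the following question.

\begin{question}\label{q1}
Is (\ref{known}(iii)) true for every ring of dimension $d\geq 3$?
\end{question}

For lower rank, Bhatwadekar and Sridharan \cite{BS3} introduced groups $E^n(A)$ in the range $2n\geq d+3$. They used them for modules with $P\oplus A$ free over regular rings containing a field. Asok and Fasel \cite{AF} compared these groups with motivic cohomotopy. For arbitrary $P$ in this range, Mandal and Mishra \cite{MM} constructed a complete obstruction in a monoid of homotopy classes, under smoothness hypotheses over a field. Recently Subarna Mandal \cite{Ma} treated stably free modules over smooth affine $\overline{\mathbb F}_p$-algebras for $2n\geq d+2$. For singular rings we know only of special cases, such as the results of Das \cite{Da} on polynomial algebras containing $\mathbb Q$, and those of Das and Zinna \cite{DZ} and van der Kallen \cite{vdK} on unimodular rows.

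\begin{question}\label{q2}
Let $A$ be any ring and let $2n\geq d+3$. Does every projective module of rank $n$ have an Euler class, lying in a group of cycles, which vanishes exactly when the module splits?
\end{question}

As far as we know, both questions were open. We answer both affirmatively. A {\it cycle} is an ideal $J$ of height $\geq n$ together with a surjection $P/JP\to J/J^2$. In (\ref{def}) we define $E(A,P)$ as the group of cycles modulo principal divisors on framed subschemes of codimension $n-1$. Our main result is the following (\ref{main}).

\begin{theorem}
Let $A$ be a ring of dimension $d$ and let $P$ be a projective $A$-module of rank $n$, where $2n\geq d+3$.

$(i)$ All linear forms $P\to A$ whose image has height $\geq n$ define the same class $e(P)\in E(A,P)$.

$(ii)$ If $\hh J\geq n$, then a surjection $\omega:P/JP\to J/J^2$ lifts to a surjection $P\to J$ if and only if $(J,\omega)$ has class $e(P)$.

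$(iii)$ $P$ splits if and only if $e(P)=0$.
\end{theorem}

No assumption is made on the singularities, the characteristic or the residue fields. We make no claim for $2n\leq d+2$. The group is twisted by $P$, as the corresponding group in topology is, but it involves only the restrictions of $P$ to subschemes of dimension $\leq d-n+1$. In two basic cases it is one of the classical groups, and we obtain the following results (\ref{top}, \ref{sf}).

\begin{theorem}
Let $A$ be a ring of dimension $d\geq 3$, let $P$ be a projective $A$-module of rank $d$ and let $\chi:L\cong\det P$. Then $e(P,\chi)\in E(A,L)$ is well defined, and it vanishes if and only if $P$ splits.
\end{theorem}

\begin{theorem}
Let $A$ be a ring of dimension $d$ and let $P$ be a stably free $A$-module of rank $n$, where $2n\geq d+3$. Each stable trivialization of $P$ determines a class in $E^n(A)$, and this class vanishes if and only if $P$ splits.
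\end{theorem}

Our method comes from Keshari's paper \cite{Ke} on cancellation, which builds on Lindel \cite{Li} and Wiemers \cite{Wi}. There $P$ is compared with a free module by two maps whose composites are multiplication by an element $s$. Once the problem is solved modulo a power of $s$, what remains concerns a row congruent to $(1,0,\ldots,0)$ modulo $s^2$. That row is patched with the trivial row over $A\times_{A/s^2}A$, and the solution over this ring is carried back to $P$.

We observe that this argument does not need the linear forms to be unimodular. It is enough that $s$ lies in their image. This gives a transitivity theorem for forms with zeros (\ref{trans}), which allows us to remove a boundary from the zeros of a form. Forms congruent to a fixed one modulo $s^2$ also supply all the boundaries we need (\ref{supply}), and so take the place of the free summand that $P$ may lack. The other ingredient is to join two forms by a pencil in general position, including its point at infinity. An idempotent argument then replaces the appeal to homotopy invariance.

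\section{Preliminaries}

Let $P$ be a projective $A$-module and put $P^*=\Hom(P,A)$. For $a\in P^*$ we write $O(a)=a(P)$ and $V(a)=V(O(a))$. The same notation applies to $a\wedge\phi$, which is the form $x\wedge y\mapsto a(x)\phi(y)-a(y)\phi(x)$ on $\wedge^2P$. Note that $O(a\wedge\phi)\subset O(a)O(\phi)$. A congruence of forms modulo an ideal $I$ means a congruence modulo $IP^*=\Hom(P,I)$. For a module $M$ and a prime $\p$, the image of $x\in M$ in $M(\p)=M\otimes k(\p)$ is denoted by $x(\p)$. The unit ideal has infinite height, and $D(s)$ is the complement of $V(s)$.

For $\phi\in P^*$ and $\xi\in\wedge^2P$, let $\xi_\phi\in P$ be the contraction, given by $(x\wedge y)_\phi=\phi(y)x-\phi(x)y$. Since $\phi(\xi_\phi)=0$, the map $\tau(\phi,\xi):x\mapsto x+\phi(x)\xi_\phi$ is an automorphism of determinant $1$. It acts on forms by
$$a\,\tau(\phi,\xi)=a+(a\wedge\phi)(\xi)\,\phi .$$
Let $\EL(P)$ be the group generated by these automorphisms. It is compatible with isomorphisms of modules and with finite products of rings. Since $\phi$ and $\xi$ can be lifted, {\it the map $\EL(P)\to\EL(P/IP)$ is surjective for every ideal $I$}.

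We write $E_n(A)$ for the elementary group. Its subgroup $E_n(A,I)$ is the normal closure of the elementary matrices with off-diagonal entry in $I$. The row $(1,0,\ldots,0)$ is denoted by $e_1$.

The following results are due to Serre \cite{Se}, Bass \cite{Ba} and Vaserstein \cite{Va}.

\begin{theorem}\label{serre}
Let $B$ be a ring of dimension $\leq m$.

$(i)$ Every projective $B$-module of rank $>m$ splits.

$(ii)$ If $n\geq m+2$, then $E_n(B)$ acts transitively on unimodular rows of length $n$. Stably free $B$-modules of rank $>m$ are free.

$(iii)$ If $n\geq m+2$, then $\GL_n(B)/E_n(B)\to K_1(B)$ is bijective.
\end{theorem}

The next lemma is due to Suslin (\cite{Su}, \S 1).

\begin{lemma}\label{suslin}
If $n\geq 3$, then $\EL(B^n)=E_n(B)$ for every ring $B$.
\end{lemma}

We shall often use the following standard fact. It holds because a finitely generated idempotent ideal is generated by an idempotent.

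\begin{lemma}\label{idem}
Let $I\subset N$ be ideals. Then $I+N^2=N$ if and only if $I=N\cap N'$ for an ideal $N'$ comaximal with $N$, that is, if and only if $A/N$ is a direct factor of $A/I$.
\end{lemma}

The next lemma is a form of the basic element theorem of Eisenbud and Evans \cite{EE}; see also Plumstead \cite{Pl}. We include their argument, since we need a variable rank and allow finite residue fields.

\begin{lemma}\label{gp}
Let $M'\subset M$ be $A$-modules, let $x\in M$ and let $W\subset\Spec A$ be closed. Let $r(\p)$ be the dimension of the span of $M'$ in $M(\p)$. Then there is $y\in x+M'$ such that $y(\p)\neq0$ whenever $\hh\p<r(\p)$, and also whenever $\p\in W$ and $\dim W<r(\p)$.
\end{lemma}

\begin{proof}
Let $\delta(\p)$ be the height of $\p$ in $W$ if $\p\in W$, and $\hh\p$ otherwise. It suffices to have $y(\p)\ne0$ whenever $\delta(\p)<r(\p)$. Consider tuples $y_0\in x+M'$, $y_1,\ldots,y_j\in M'$ whose span in $M(\p)$ has dimension
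$$\rho(\p)\geq\min(j+1,\;r(\p)-\delta(\p))\quad\mbox{for all }\p. \eqno(*)$$
One such tuple consists of $x$ and generators of $M'$. We want one with $j=0$, so it is enough to shorten a tuple with $j\geq1$.

Call $\p$ critical if $\rho(\p)=r(\p)-\delta(\p)\leq j$. Divide $\Spec A$ into finitely many locally closed sets, each inside or outside $W$, on which $\rho$ and $r$ are constant. By $(*)$, a critical prime is minimal in its set. So there are finitely many critical primes $\p_1,\ldots,\p_t$. Order them so that none contains an earlier one.

We arrange, for $l=1,\ldots,t$ in turn, that $y_j(\p_l)$ lies in the span of the $y_i(\p_l)$ with $i<j$. If it does not, then one of these $y_i(\p_l)$ is a combination of the others, because $\rho(\p_l)\leq j$. Replace this $y_i$ by $y_i+cy_j$, where $c\in\p_1\cdots\p_{l-1}\setminus\p_l$. This changes neither $\rho$ nor the situation at the earlier primes. Finally drop $y_j$. Then $\rho$ is unchanged at the critical primes and falls by at most one elsewhere, so $(*)$ holds for the shorter tuple.
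\end{proof}

Ordering the primes in the same way shows the following. Given finitely many distinct primes $\p_l$ and elements $\lambda_l\in k(\p_l)$, there is $c\in A$ with $\lambda_l+c\neq0$ in $k(\p_l)$ for all $l$. We use this to connect two forms by pencils.

\begin{lemma}\label{pencil}
Let $P$ be projective of rank $n\geq3$. Let $\alpha,\beta\in P^*$ be such that $O(\alpha)$ and $O(\beta)$ have height $\geq n$. Then there is $\gamma\in P^*$ such that $O(\gamma)$ has height $\geq n$, and $O(\alpha\wedge\gamma)$ and $O(\beta\wedge\gamma)$ have height $\geq n-1$.
\end{lemma}

\begin{proof}
Let $U(\p)$ be the span of $\alpha(\p)$ and $\beta(\p)$. Apply (\ref{gp}) to $M=M'=P^*/(A\alpha+A\beta)$. We get $\gamma$ such that $\gamma(\p)\notin U(\p)$ whenever $\hh\p<n-\dim U(\p)$.

Let $\Sigma$ be the set of primes of height $\leq n-2$ with $\gamma(\p)\in U(\p)$. Such a prime has height exactly $n-2$, and $\dim U(\p)=2$. It is therefore minimal over $O(\alpha\wedge\beta\wedge\gamma)$, so $\Sigma$ is finite. Adding multiples of $\alpha$ or $\beta$ to $\gamma$ does not change $\Sigma$. At the other primes of height $\leq n-2$, both $\alpha\wedge\gamma$ and $\beta\wedge\gamma$ are nonzero.

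For $\p\in\Sigma$ write $\gamma(\p)=\lambda_\p\alpha(\p)+\mu_\p\beta(\p)$. Add a multiple of $\beta$ to $\gamma$ so that all $\mu_\p$ are nonzero. Then $\hh O(\alpha\wedge\gamma)\geq n-1$. Let $\Sigma'$ be the finite set of primes of height $n-1$ containing $O(\alpha\wedge\gamma)$. For $\p\in\Sigma'$ we have $\alpha(\p)\neq0$ and $\gamma(\p)=\lambda_\p\alpha(\p)$ for some $\lambda_\p$. Add a multiple of $\alpha$ to $\gamma$ so that $\lambda_\p\neq0$ for all $\p\in\Sigma\cup\Sigma'$. This does not change $\alpha\wedge\gamma$, and the new $\gamma$ has the required properties.
\end{proof}

\section{Main Theorem}

We first prove the transitivity theorem on which the main result rests. For $J=B$ it is essentially the theorem of Bass. The second case of the proof adapts the proof of (\cite{Ke}, Lemma 3.3).

\begin{proposition}\label{trans}
Let $B$ be a ring and let $P$ be a projective $B$-module of rank $n\geq\dim B+2$. Let $a,b\in P^*$ satisfy $O(a)=O(b)=J$ and $a\equiv b$ modulo $J^2$. Then $b=a\epsilon$ for some $\epsilon\in\EL(P)$.
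\end{proposition}

\begin{proof}
By Noetherian induction, we may assume the result over $B/I$ for every nonzero ideal $I$. Elements of $\EL(P/IP)$ lift to $\EL(P)$. So for any one such $I$ we may assume that $b\equiv a$ modulo $I$.

\medskip
{\it Case 1: $J$ is nilpotent.} If $J^2=0$, then $a=b$. Otherwise choose $k\geq2$ with $J^k\neq0=J^{k+1}$, and assume that $b\equiv a$ modulo $J^k$.

Let $S\subset P^*$ be generated by the forms $(a\wedge\phi)(\xi)\phi$. We claim that $J^2P^*\subset JS$. This can be checked locally, so let $f_1,\ldots,f_n$ be a basis of $P^*$ and write $a=\sum a_if_i$. For $i\neq l$, the module $S$ contains $a_if_l$ and $(a_l-a_i)(f_l+f_i)$. Thus $JS$ contains $a_ia_jf_l$ unless $i=j=l$. For $i\ne l$, it also contains
$$a_l^2f_l=a_l(a_l-a_i)(f_l+f_i)-a_l^2f_i+a_la_if_l+a_la_if_i .$$
This proves the claim.

Hence $b-a=\sum_i(a\wedge\phi_i)(\xi_i)\phi_i$ with $\xi_i\in J^{k-1}\wedge^2P$. Put $\epsilon=\prod_i\tau(\phi_i,\xi_i)$. In the expansion of $a\epsilon$, the terms involving two or more $\xi_i$ lie in $J^{2k-1}P^*=0$. So $a\epsilon=b$.

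\medskip
{\it Case 2: $J$ is not nilpotent.} Choose a prime $\p\not\supset J$. Then $a$ is part of a basis of $P^*_\p$. So there is a map $q:P\to B^n$ which is invertible at $\p$ and has first coordinate $e_1q=a$. Clearing denominators in its inverse gives $s\notin\p$ and $p:B^n\to P$ with
$$pq=s\cdot\mathrm{id},\qquad qp=s\cdot\mathrm{id}.$$
Since $ap=se_1$, we have $s\in J$. Since $s^3\neq0$, we may assume that $b=a+s^3\theta$ with $\theta\in P^*$. Put $v=e_1+s^2\theta p$. Then $b=vq$. The ideal generated by the entries of the row $v$ contains $O(b)$, hence $s$. It also contains an element of $1+s^2B$. So $v$ is unimodular.

Let $R=\{(x,y)\in B\times B: x\equiv y \bmod s^2\}$. This ring is finite over $B$ and has the same dimension. The pair $(v,e_1)$ is a row over $R$. It is unimodular, because every prime of $R$ contains the kernel of one of the two projections. By (\ref{serre}(ii)) there is $(\Theta_1,\Theta_2)\in E_n(R)$ with $e_1\Theta_1=v$ and $e_1\Theta_2=e_1$. The matrices $\Theta_1$ and $\Theta_2$ are products of elementary matrices whose corresponding entries agree modulo $s^2$. Therefore
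$$\Delta=\Theta_2^{-1}\Theta_1\in E_n(B,s^2B),\qquad e_1\Delta=v.$$

The matrix $\Delta$ is a product of matrices $\Delta_0=1+s^2x\,uw$. Here $x\in B$, $u$ is a column, and $w$ is a row with $wu=0$ and $wu'=1$ for some column $u'$. Put $\epsilon_0=\tau(wq,\;x\,pu\wedge pu')$. Since $wqp=sw$, we have $\epsilon_0=1+sx\,(pu)(wq)$, and so $q\epsilon_0=\Delta_0q$. The product $\epsilon\in\EL(P)$ of these automorphisms satisfies $q\epsilon=\Delta q$. Hence $a\epsilon=e_1\Delta q=vq=b$.
\end{proof}

For the rest of this section, $A$ is a ring of dimension $d$ and $P$ is a projective $A$-module of rank $n$, with $2n\geq d+3$. For $n>d$ there are no nonzero cycles and (\ref{serre}(i)) gives everything, so we assume that $n\leq d$. Then $n\geq3$, and
$$\hh N\geq n-1\quad\Longrightarrow\quad\dim A/N\leq d-n+1\leq n-2 .$$

\begin{definition}\label{def}
A {\it cycle} is a pair $z=(J,\omega)$, where $\hh J\geq n$ and $\omega:P/JP\to J/J^2$ is a surjection, taken up to the action of $\EL(P/JP)$. Its support is $|z|=V(J)$. The cycle with $J=A$ is written $0$. Two cycles with disjoint supports have a sum, given by the Chinese remainder theorem. Each cycle is uniquely a sum of cycles with connected, pairwise disjoint supports. We regard it in this way as an element of the free abelian group $G(A,P)$ on the nonzero connected cycles.

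If $a\in P^*$, $\hh J\geq n$ and $O(a)+J^2=J$, we write $(J,a)$ for the cycle induced by $a$. It depends only on $a$ modulo $J^2$. In particular, let $Y$ be an open and closed subset of $V(a)$ consisting of primes of height $\geq n$, and let $A/J$ be the corresponding direct factor of $A/O(a)$. We put $Z(a,Y)=(J,a)$, and we write $Z(a)$ when $Y=V(a)$. The cycles $Z(a)$ are called {\it global}.

A {\it framed triple} $(N,c,\phi)$ consists of an ideal $N$ of height $\geq n-1$ and forms $c,\phi\in P^*$ such that
$$O(c\wedge\phi)+N^2=N,\qquad O(\phi)+N=A,\qquad \hh(O(c)+N)\geq n .$$
Its {\it boundary} is the cycle $(O(c)+N,\,c)$, and its {\it carrier} is $V(N)$. We define $E(A,P)$ to be the quotient of $G(A,P)$ by the subgroup generated by all boundaries. The class of a cycle $z$ is denoted by $[z]$.
\end{definition}

For example, let $P=A^n$ and let $\phi$ be the last coordinate. Then $c_1,\ldots,c_{n-1}$ generate $N/N^2$, and the boundary is the divisor of $c_n$ on $V(N)$. In general, a framed triple and its boundary depend only on $c$ and $\phi$ modulo $N^2$.

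Since elements of $\EL(P/JP)$ lift to $P$, a cycle $(J,\omega)$ is global if and only if $\omega$ itself lifts to a surjection $P\to J$. Global cycles exist by (\ref{gp}).

The next lemma moves a form along one part of a pencil and leaves the rest fixed. It is a variant of the idempotent argument of Mohan Kumar \cite{MK}.

\begin{lemma}\label{cut}
Let $a,\phi\in P^*$ and let $N$ be an ideal with $O(a\wedge\phi)+N^2=N$. Let $h\in A$, and let $s\in A$ be comaximal with $N$. Then there are $b\in P^*$ and an ideal $N'$ comaximal with $N$ such that
$$N\cap N'\subset O(a)\cap O(b),\qquad b\equiv a+h\phi\bmod N^2,\qquad b\equiv a\bmod s^2N'^2 .$$
\end{lemma}

\begin{proof}
By (\ref{idem}), $O(a\wedge\phi)=N\cap N'$ with $N+N'=A$. Choose $e\in s^2N'^2$ with $e\equiv h$ modulo $N^2$, and put $b=a+e\phi$. Then $b\wedge\phi=a\wedge\phi$, which gives the first assertion.
\end{proof}

In this situation the zeros of $a$ and $b$ lie in the disjoint union of $V(N)$ and $V(N')$. On $V(N')$ the two forms have the same zero scheme, with ideal $K=O(a)+N'$, and they agree modulo $K^2$. On $V(N)$ the same holds for $b$ and $a+h\phi$.

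We now produce boundaries.

\begin{lemma}\label{supply}
Let $\psi,\phi\in P^*$ and $s\in O(\psi\wedge\phi)$. Let $c\in P^*$ satisfy $c\equiv\psi$ modulo $s^2$. Then $Y=V(c)\cap D(s)$ is closed. If all primes in $Y$ have height $\geq n$, then $Z(c,Y)$ is the boundary of a framed triple with carrier contained in $D(s)$.
\end{lemma}

\begin{proof}
Write $s=(\psi\wedge\phi)(\xi)$. Then $(c\wedge\phi)(\xi)=st$ with $t\equiv1$ modulo $s$. So $V(c\wedge\phi)$ lies in the disjoint union of $V(s)$ and $V(t)$. Hence $V(c\wedge\phi)\cap D(s)$ and $Y$ are closed.

Put $x=\xi_\psi$, so that $\phi(x)=-s$, and put $H=\{\chi\in P^*:\chi(x)=0\}$. Apply (\ref{gp}) to the image of $c$ in $M=P^*/A\phi$, with $M'$ the image of $s^2c(x)^2H$. If $s\,c(x)\notin\p$, then $r(\p)=n-1$. So we get
$$c'=c+s^2c(x)^2\chi,\qquad\chi\in H,$$
such that every prime in $V(c'\wedge\phi)\cap D(s\,c(x))$ has height $\geq n-1$. The form $c'$ is the composite of $c$ with the unipotent automorphism $y\mapsto y+s^2c(x)\chi(y)x$. Therefore $O(c')=O(c)$. Also $c'\equiv c$ modulo $O(c)^2$ and modulo $s^2$. So we may replace $c$ by $c'$, and this does not change $c(x)$.

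Suppose that $\p\in V(c\wedge\phi)\cap D(s)$ contains $c(x)$. Then $c(\p)$ is a multiple of $\phi(\p)$, and evaluation at $x$ shows that $c(\p)=0$. So $\p\in Y$ and $\hh\p\geq n$. Thus all primes in $V(c\wedge\phi)\cap D(s)$ have height $\geq n-1$. Let $A/N$ be the direct factor of $A/O(c\wedge\phi)$ with this support. Since $s\in O(\phi)$, the triple $(N,c,\phi)$ is framed, and its boundary is $Z(c,Y)$.
\end{proof}

To apply this lemma, let $I$ be an ideal of height $\geq n-1$. Using (\ref{serre}(i)) twice, we see that $P^*/IP^*$ has a free summand of rank $2$. So
$$\mbox{there are $\psi,\phi\in P^*$ with } O(\psi\wedge\phi)+I=A. \eqno(\dagger)$$

\begin{corollary}\label{negative}
Let $z$ be a cycle. Let $W_1$ be a closed set disjoint from $|z|$, and let $W_2$ be a closed set of dimension $<n$. Then there is a cycle $z'$ with support disjoint from $|z|\cup W_1\cup W_2$, such that $z+z'$ is the boundary of a framed triple with carrier disjoint from $W_1$.
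\end{corollary}

\begin{proof}
Let $z=(J,\omega)$. By $(\dagger)$ we can choose $s\in O(\psi\wedge\phi)$ which vanishes on $W_1$ and satisfies $s\equiv1$ modulo $J$. Choose $c\in P^*$ which induces $\omega$ and satisfies $c\equiv\psi$ modulo $s^2$. By (\ref{gp}), we can add an element of $s^2J^2P^*$ to $c$ so that the primes of $V(c)$ outside $V(sJ)$ have height $\geq n$ and do not lie in $W_2$. Now apply (\ref{supply}).
\end{proof}

We can now define the Euler class.

\begin{proposition}\label{well}
All global cycles have the same class in $E(A,P)$. We denote this class by $e(P)$.
\end{proposition}

\begin{proof}
Let $Z(\alpha)$ and $Z(\beta)$ be global cycles. By (\ref{pencil}) we may assume that $N=O(\alpha\wedge\beta)$ has height $\geq n-1$. Put $\theta=\beta-\alpha$. Then $N=O(\alpha\wedge\theta)$ and $N\subset O(\alpha)\cap O(\beta)$.

By $(\dagger)$ there is $s\in O(\psi\wedge\phi)$ with $s\equiv1$ modulo $N$. Choose $a\in P^*$ with
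$$a\equiv\alpha\bmod N^2,\qquad a\equiv\psi\bmod s^2 .$$
By (\ref{gp}) we may assume that the primes of $V(a)$ outside $V(sN)$ have height $\geq n$. We have $O(a\wedge\theta)+N^2=N$. So (\ref{cut}), applied to $a$ and $\theta$ with $h=1$, gives $b$ and $N'$ with
$$b\equiv\beta\bmod N^2,\qquad b\equiv a\bmod s^2N'^2 .$$
In particular $b\equiv\psi$ modulo $s^2$.

On $V(N)$, which lies in $D(s)$, the forms $a$ and $b$ have the cycles $Z(\alpha)$ and $Z(\beta)$. On $V(N')\cap D(s)$ they have one and the same cycle $w$. By (\ref{supply}), both $Z(\alpha)+w$ and $Z(\beta)+w$ are boundaries. Hence $[Z(\alpha)]=[Z(\beta)]$.
\end{proof}

It remains to show that every cycle of class $e(P)$ is global. The next lemma is the place where (\ref{trans}) is used.

\begin{lemma}\label{remove}
Let $z$ be the boundary of a framed triple $(N,c,\phi)$. Let $w$ be a cycle with support disjoint from $V(N)$. Then $w$ is global if and only if $w+z$ is global.
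\end{lemma}

\begin{proof}
Choose $x\in P$ with $\phi(x)\equiv1$ modulo $N$. Then $(N,\,c+(1-c(x))\phi,\,\phi)$ is a framed triple with boundary $0$. So it is enough to prove the following symmetric statement. Let $(N,c,\phi)$ and $(N,c+h\phi,\phi)$ be framed triples with boundaries $z$ and $z'$. If $w+z$ is global, then so is $w+z'$.

Put $J=O(c)+N$ and let $w+z=Z(a)$. After composing $a$ with an element of $\EL(P)$, we may assume that $a\equiv c$ modulo $J^2$. Over $B=A/N^2$, both $a$ and $c$ have image $JB$, because $|w|$ does not meet $V(N)$. Also $\dim B\leq n-2$. By (\ref{trans}) and lifting, there is $\epsilon\in\EL(P)$ with $a\epsilon\equiv c$ modulo $N^2$. Since $Z(a\epsilon)=Z(a)$, we may replace $a$ by $a\epsilon$.

Now $O(a\wedge\phi)+N^2=N$. Apply (\ref{cut}) with $s=1$. The resulting form $b$ has the cycle $z'$ on $V(N)$. On $V(N')$ it has the same cycle as $a$, namely $w$. Thus $Z(b)=w+z'$.
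\end{proof}

Call a cycle $z$ {\it neutral} if, for every cycle $w$ with $|w|\cap|z|=\emptyset$, the cycle $w$ is global exactly when $w+z$ is. The last step of the following proof is modelled on (\cite{BS2}, Lemma 4.1).

\begin{proposition}\label{neutral}
Every cycle whose class in $E(A,P)$ is zero is neutral.
\end{proposition}

\begin{proof}
{\it Step 1.} Let $w$ be a cycle, let $W_1$ be a closed set disjoint from $|w|$, and let $W_2$ be a closed set of dimension $<n$. We construct a cycle $w''$ with support disjoint from $W_1\cup W_2$ and with the following property. For every cycle $y$ supported in $W_1$, the cycle $y+w$ is global if and only if $y+w''$ is.

By (\ref{negative}) there is a boundary $w+w'$ whose carrier $C$ misses $W_1$. By (\ref{negative}) again, there is a boundary $w'+w''$ whose carrier misses $W_1\cup|w|$, and such that $|w''|$ misses $W_2\cup C$. By (\ref{remove}), each of $y+w$ and $y+w''$ is global if and only if $y+w+w'+w''$ is.

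\medskip
{\it Step 2. Boundaries are neutral.} Let $z$ be a boundary with carrier $C$, and let $|w|$ miss $|z|$. Use Step 1 with $W_1=|z|$ and $W_2=C$, for $y=0$ and for $y=z$. This reduces us to the case where $|w|$ misses $C$, which is (\ref{remove}).

\medskip
{\it Step 3. Let $z_1$ be neutral and let $|z_2|$ miss $|z_1|$. Then $z_2$ is neutral if and only if $z_1+z_2$ is.} If $z_2$ is neutral, this is clear. Suppose that $z_1+z_2$ is neutral, and let $|w|$ miss $|z_2|$. By Step 1 with $W_1=|z_2|$ and $W_2=|z_1|$, we may assume that $|w|$ also misses $|z_1|$. Then each of $w$ and $w+z_2$ is global if and only if $w+z_1+z_2$ is.

\medskip
{\it Step 4.} Let $[z]=0$. Then
$$z+\sum_iu_i=\sum_jv_j\quad\mbox{in }G(A,P),$$
where the $u_i$ and $v_j$ are boundaries. Let $x_1,\ldots,x_t$ be the connected cycles occurring on either side, listed with multiplicity. Each side partitions this list into blocks, one block for each of its summands.

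By (\ref{negative}) we can choose $x_1',\ldots,x_t'$ in turn so that each $x_l+x_l'$ is a boundary, and so that the supports of the $x_l'$ miss each other and the supports of all $x_1,\ldots,x_t$. For each summand $y$, let $y'$ be the sum of the $x'_l$ over the block of $y$. Then $y+y'$ is a sum of boundaries with disjoint supports, so it is neutral. By Step 3, $y$ is neutral if and only if $y'$ is. In particular all $u_i'$ and $v_j'$ are neutral. In the equation
$$z'+\sum_iu_i'=\sum_jv_j'$$
the summands on each side have disjoint supports. So Step 3 shows that $z'$ is neutral, and hence $z$ is neutral.
\end{proof}

We are ready to answer (\ref{q2}).

\begin{theorem}\label{main}
Let $A$ be a ring of dimension $d$ and let $P$ be a projective $A$-module of rank $n$, where $2n\geq d+3$. Then a cycle $w$ is global if and only if $[w]=e(P)$. In particular, $P$ splits if and only if $e(P)=0$.
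\end{theorem}

\begin{proof}
A global cycle has class $e(P)$ by (\ref{well}). Conversely, let $[w]=e(P)$. By (\ref{gp}) there is a global cycle $w_0$ whose support misses $|w|$. By (\ref{negative}) there is $w'$, with support disjoint from $|w|\cup|w_0|$, such that $[w+w']=0$. Since $[w_0]=[w]$, we also have $[w_0+w']=0$. By (\ref{neutral}), both $w+w'$ and $w_0+w'$ are neutral. As $w_0$ is global, so is $w_0+w+w'$, and therefore so is $w$.

The cycle $0$ is global exactly when there is a surjection $P\to A$. This gives the last assertion.
\end{proof}

\begin{corollary}\label{split}
If $P$ splits, then $E(A,P)$ is the quotient of $G(A,P)$ by the subgroup generated by the global cycles.
\end{corollary}

\begin{proof}
Here $e(P)=0$. So by (\ref{main}) a cycle has class zero if and only if it is global. In particular, global cycles have class zero and boundaries are global.
\end{proof}

We end this section by making precise how little $E(A,P)$ depends on $P$.

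\begin{proposition}\label{compare}
Let $F$ be another projective module of rank $n$. Suppose that for each ideal $N$ of height $\geq n-1$ we are given a nonempty set $\CS(N)$ of isomorphisms $F/NF\to P/NP$, such that

$(i)$ for $N\subset N_1$, reduction maps $\CS(N)$ into $\CS(N_1)$, and

$(ii)$ for $\hh J\geq n$, any two elements of $\CS(J)$ differ by an element of $\EL(F/JF)$.

\noindent Then $(J,\omega)\mapsto(J,\omega\sigma)$, with $\sigma\in\CS(J)$, induces an isomorphism $E(A,P)\cong E(A,F)$.
\end{proposition}

\begin{proof}
By $(ii)$ the rule is a well defined bijection on cycles, and by $(i)$ it respects sums. Let $(N,c,\phi)$ be a framed triple for $P$. Take $\sigma\in\CS(N^2)$, and lift the forms $c\sigma$ and $\phi\sigma$ on $F/N^2F$ to forms on $F$. This gives a framed triple for $F$. By $(i)$, its boundary corresponds to that of $(N,c,\phi)$. The same argument applies to $\sigma^{-1}$.
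\end{proof}

\section{For modules of top rank}

In this section $A$ is a ring of dimension $d\geq3$ and $L$ is a projective $A$-module of rank one. We put $F=L\oplus A^{d-1}$ and identify $\det F$ with $L$.

We recall the definitions of \cite{BS2}. Consider pairs $(J,\omega)$, where $J$ is primary for a maximal ideal of height $d$ and $\omega:F/JF\to J/J^2$ is a surjection, taken up to $\SL(F/JF)$. The Euler class group $E(A,L)$ is the free abelian group on these pairs, modulo the elements induced by surjections from $F$ onto ideals of height $d$.

Let $P$ have rank $d$ and let $\chi:L\cong\det P$. Choose a surjection $\alpha:P\to J$ with $\hh J\geq d$, and an isomorphism $\sigma:F/JF\to P/JP$ of determinant $\chi$. The Euler class $e(P,\chi)$ is by definition the class of $(J,\alpha\sigma)$. The following result answers (\ref{q1}).

\begin{theorem}\label{top}
Let $A$ be a ring of dimension $d\geq3$, let $P$ be a projective $A$-module of rank $d$ and let $\chi:L\cong\det P$.

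$(i)$ The class $e(P,\chi)\in E(A,L)$ is independent of $\alpha$ and $\sigma$.

$(ii)$ Let $\hh J\geq d$, let $\omega:F/JF\to J/J^2$ be a surjection and let $\sigma:F/JF\to P/JP$ have determinant $\chi$. Then $\omega\sigma^{-1}$ lifts to a surjection $P\to J$ if and only if $(J,\omega)$ has class $e(P,\chi)$.

$(iii)$ $P$ splits if and only if $e(P,\chi)=0$.
\end{theorem}

\begin{proof}
If $\hh J\geq d$, then $A/J$ is Artinian. So $F/JF$ is free and $\EL(F/JF)=\SL(F/JF)$. By (\ref{split}), it follows that $E(A,F)=E(A,L)$.

For $\hh N\geq d-1$, let $\CS(N)$ be the set of isomorphisms $F/NF\to P/NP$ of determinant $\chi$. Since $\dim A/N\leq1$, the two modules are isomorphic by (\ref{serre}(i)). The determinant of an isomorphism can be corrected by scaling a free coordinate, so $\CS(N)$ is nonempty. The hypotheses of (\ref{compare}) therefore hold. The resulting isomorphism $E(A,P)\cong E(A,L)$ takes $e(P)$ to $e(P,\chi)$. Now apply (\ref{well}) and (\ref{main}).
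\end{proof}

As an application, we get a statement in which the group does not appear.

\begin{corollary}
Let $P$ and $Q$ be projective modules of rank $d\geq 3$ over a ring $A$ of dimension $d$. Let $\alpha:P\to J$ and $\beta:Q\to J$ be surjections onto an ideal of height $d$. Assume that the induced maps to $J/J^2$ correspond under an isomorphism $P/JP\cong Q/JQ$ whose determinant lifts to an isomorphism $\det P\cong\det Q$. Then an ideal of height $\geq d$ is a quotient of $P$ if and only if it is a quotient of $Q$. In particular, $P$ splits if and only if $Q$ splits.
\end{corollary}

\begin{proof}
Identify both determinants with $L=\det P$. Then $P$ and $Q$ have the same Euler class in $E(A,L)$, and (\ref{top}(ii)) applies.
\end{proof}

\section{For stably free modules}

Let $A$ be a ring of dimension $d$ and let $2n\geq d+3$, with $n\leq d$. The group $E^n(A)$ of \cite{BS3} is defined as follows. Take the free abelian group on pairs $(J,\omega)$, where $\hh J=n$, $V(J)$ is connected, and $\omega:(A/J)^n\to J/J^2$ is a surjection taken up to $E_n(A/J)$. Then divide by the elements induced by surjections from $A^n$ onto ideals of height $n$. By (\ref{suslin}) and (\ref{split}), we have $E^n(A)=E(A,A^n)$.

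Let $\chi:P\oplus A^k\cong A^{n+k}$ be a stable trivialization. For an ideal $N$, let $\CS(N)$ be the set of isomorphisms $\sigma:(A/N)^n\to P/NP$ such that $\chi\circ(\sigma\oplus\mathrm{id})$ has trivial class in $K_1(A/N)$.

\begin{theorem}\label{sf}
Let $A$ be a ring of dimension $d$, let $2n\geq d+3$ and let $\chi:P\oplus A^k\cong A^{n+k}$. Choose a surjection $\alpha:P\to J$ with $\hh J\geq n$, and choose $\sigma\in\CS(J)$. Then the class of $(J,\alpha\sigma)$ in $E^n(A)$ depends only on $P$ and $\chi$. It vanishes if and only if $P$ splits.
\end{theorem}

\begin{proof}
Let $\hh N\geq n-1$, so that $\dim A/N\leq n-2$. By (\ref{serre}(ii)), the module $P/NP$ is free. By (\ref{serre}(iii)), the set $\CS(N)$ is nonempty and is a single orbit of $E_n(A/N)$. So (\ref{compare}) gives an isomorphism $E(A,P)\cong E^n(A)$, which takes $e(P)$ to the class of $(J,\alpha\sigma)$. The result follows from (\ref{well}) and (\ref{main}).
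\end{proof}

\end{document}
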